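\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\operatorname{PP}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Powers of twists and varieties without finite covers]{Powers of Twists and Projective Varieties without Finite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group is infinite and has no nontrivial finite quotient. In particular, this group has no nontrivial finite-dimensional linear representation. It is obtained by killing an odd power of the twists around the mirrors of an arithmetic group generated by reflections. We show that it is infinite by a ping-pong argument on winding numbers, which resembles Seo's argument for powers of Dehn twists.
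\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Main Theorem}

All varieties in this paper are complex and connected. Let $X$ be a smooth projective variety, and let $D\subset X$ be a smooth divisor with components $D_1,\dots,D_l$. A \emph{meridian} $\gamma_i\in\pi_1(X\setminus D)$ is the class of a small positive loop around $D_i$, which is defined up to conjugacy. For $q\geq1$, we put
$$G_q=G_q(X,D)=\pi_1(X\setminus D)/\langle\!\langle\gamma_1^q,\dots,\gamma_l^q\rangle\!\rangle .$$
On the moduli space of curves, the meridians of the boundary are the Dehn twists, and the corresponding quotient is the mapping class group modulo their $q$-th powers. We will treat meridians as twists in general.

\begin{theorem}[Main theorem]\label{thm:main}
There are a smooth projective variety $X$ of dimension $8$, a smooth divisor $D\subset X$ and a positive integer $e$ such that the following hold for every $q\geq3$ prime to $2e$.
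\begin{enumerate}
\item\label{m1} The group $G_q$ contains the free product $(\mathbb Z/q)*(\mathbb Z/q)$.
\item\label{m2} Every finite quotient of $G_q$ is trivial.
\item\label{m3} For every $m\geq2$, the group $G_q$ is the fundamental group of a smooth projective variety of dimension $m$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:etale}
There is a smooth projective surface with infinite fundamental group and trivial \'etale fundamental group.
\end{corollary}

\begin{proof}
Take $m=2$. The \'etale fundamental group is the profinite completion of the topological one.
\end{proof}

\begin{corollary}\label{cor:linear}
There is a smooth projective surface with infinite fundamental group $G$ such that every homomorphism $G\to\operatorname{GL}_n(F)$ is trivial, for all $n$ and all fields $F$.
\end{corollary}

\begin{proof}
Take the same surface. The image of $G$ is finitely generated and linear, so it is residually finite by Malcev's theorem. It has no nontrivial finite quotient, so it is trivial.
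\end{proof}

Eyssidieux--Funar \cite[Section 1]{EF} record as an important open question whether a projective surface can have an infinite fundamental group without a complex linear representation of infinite image; see also \cite{BKT}. Corollary \ref{cor:linear} answers this question. We know of no earlier example for either corollary.

The closest earlier work is due to Toledo \cite{To}, who found the first projective varieties whose fundamental groups are not residually finite. He removes a totally geodesic divisor from a compact locally symmetric variety, and applies a theorem of Raghunathan \cite{Ra}, which builds on Deligne \cite{De}, to a tube around the divisor. We use the same lattices and the same tubes. Nori and Catanese--Koll\'ar gave further examples; see \cite{CK} and \cite[Chapter 8]{ABCKT}. All these groups map onto lattices, so they have many finite quotients. Our additional step is to divide by a reflection, which makes the ambient variety simply connected, and then to give the branch divisor an \emph{odd} order. This destroys the map to the lattice. Changing the order along a totally geodesic branch locus is an idea of Gromov--Thurston \cite{GT}.

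Bogomolov--Katzarkov \cite{BK} proposed to obtain exotic projective groups by killing powers of vanishing cycles. Aramayona--Funar \cite{AF} and Eyssidieux--Funar \cite{EF} obtained K\"ahler groups by killing powers of Dehn twists. In \cite{EF} these groups are shown to be infinite by means of quantum representations, so they cannot answer the question above.

We need a way to detect products of twists that uses no representation. Seo \cite{Seo}, refining Koberda \cite{Ko}, gives one for Dehn twists. He records how long a lift of a curve winds along the twisting curve, and plays ping-pong with the resulting sets $\PP_n$. His exponents do not depend on the hyperbolic metric. Our argument for twists around divisors has a similar form.

\subsection{Mirror Structure}\label{sec:setup}

Let $k=\mathbb Q(\sqrt2)$ and $\cO=\mathbb Z[\sqrt2]$, and consider the form
$$f=x_1^2+\dots+x_8^2-\sqrt2\,x_9^2-\sqrt2\,x_{10}^2 .$$
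Let $\cD$ be one of the two components of the space of oriented negative definite planes in $(\mathbb R^{10},f)$. It is a Hermitian symmetric space of complex dimension $8$ and rank $2$. Let $r$ be the reflection changing the sign of $x_1$, and put
$$\Gamma=\{g\in\operatorname{O}(f,\cO)\mid g\cD=\cD,\ \ g\equiv1\text{ or }g\equiv r \pmod 3\}.$$
Let $\Gamma_0$ be the subgroup generated by all reflections in $\Gamma$. The fixed set in $\cD$ of such a reflection is a \emph{mirror}, and $\cH$ is the union of the mirrors. We take
$$X=\cD/\Gamma_0,\qquad D=\cH/\Gamma_0 .$$
By Proposition \ref{prop:X}, $X$ is a simply connected smooth projective variety and $D$ is a smooth divisor.

Fix $q\geq3$. Let $Z^\circ\to X\setminus D$ be the regular cover with group $G_{2q}$. It covers $\cD\setminus\cH$, and we let $Z$ be its metric completion. By Lemma \ref{lem:Z}, $Z$ is a proper $\operatorname{CAT}(0)$ space, and $Z\setminus Z^\circ$ is a disjoint union of copies of mirrors, which we call \emph{axes}. The cone angle around an axis $H$ is $2q\pi$. A conjugate $T_H\in G_{2q}$ of a meridian fixes $H$ pointwise and rotates around it by $\pi$. We call $T_H$ the \emph{twist} along $H$, and write
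$$t_H=T_H^q,\qquad N=\langle\, t_H\mid H\text{ an axis}\,\rangle .$$
Thus $t_H^2=1$ and $G_q=G_{2q}/N$. The geodesic from $y$ to $x$ in $Z$ is denoted by $[y,x]$.

\subsection{The Proof of Theorem \ref{thm:main}}

The following definition is justified in Section \ref{sec:lifts}.

\begin{definition}\label{def:pp}
Let $H$ be an axis and $x,y\in Z\setminus H$. There is a unique shortest path from $y$ to $x$ that touches $H$. At the point of contact, the directions toward $y$ and toward $x$ determine two points $\varphi_y,\varphi_x$ of the normal circle, which has length $2q\pi$. The \emph{winding number} is
$$w_H(y,x)=(\varphi_x-\varphi_y)/\pi\in\mathbb R/2q\mathbb Z .$$
We write $|w|\in[0,q]$ for the distance from $w$ to $0$, and put
$$\PP_n(H,y)=\{x\in Z\setminus H\mid |w_H(y,x)|\geq n\}.$$
\end{definition}

The next theorem has the same three parts as the ping-pong theorem of \cite{Seo}. It bounds the winding a priori, it says that a twist creates winding, and it says that twists along other axes do not destroy it.

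\begin{theorem}\label{thm:wind}
The following hold.
\begin{enumerate}
\item\label{w1} The function $w_H$ is continuous on $(Z\setminus H)^2$, and $w_{gH}(gy,gx)=w_H(y,x)$ for $g\in G_{2q}$. We have $|w_H(y,x)|<1$ if and only if $[y,x]$ misses $H$.
\item\label{w2} For every integer $a$, we have $w_H(y,T_H^ax)=w_H(y,x)+a$.
\item\label{w3} Let $y\in Z$ and $x\in Z^\circ$. Let $H_1,\dots,H_n$ be the axes met by $[y,x]\setminus\{y\}$, in order from $y$. Let $a_i$ be integers with $|w_{H_i}(y,x)+a_i|\geq1$, and put $g_i=T_{H_1}^{a_1}\cdots T_{H_i}^{a_i}$ and $g_0=1$. Then $d(y,g_nx)=d(y,x)$. The axes met by $[y,g_nx]\setminus\{y\}$ are the $g_{i-1}H_i$, in this order, and
$$w_{g_{i-1}H_i}(y,g_nx)=w_{H_i}(y,x)+a_i .$$
\end{enumerate}
\end{theorem}

From these three facts we deduce that a nontrivial product of $q$-th powers of twists always leaves a long winding.

\begin{theorem}\label{thm:pp}
Let $o\in Z^\circ$ and $g\in N\setminus\{1\}$. Then $go\in\PP_{q-1}(H,o)$ for some axis $H$.
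\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $e$ be given by Proposition \ref{prop:finite}, and let $q\geq3$ be prime to $2e$.

\eqref{m1} Since $G_{2q}$ acts cocompactly and the axes form a locally finite family, there are distinct axes $H,H'$ at minimal distance. A shortest segment $\alpha$ between them is perpendicular to both, and its interior meets no axis. Let $o$ be its midpoint.

Consider a nonempty word $u=T_{H_1}^{a_1}\cdots T_{H_n}^{a_n}$, where the $H_i$ alternate between $H$ and $H'$ and $1\leq|a_i|\leq(q-1)/2$. Let $u_i$ be the product of its first $i$ syllables. Join $u_{i-1}o$ to the axis $u_{i-1}H_i$ along half of $u_{i-1}\alpha$, and continue to $u_io$ along half of $u_i\alpha$. The resulting path from $o$ to $uo$ is straight at the points $u_io$. At the axis $u_{i-1}H_i$ both of its directions are normal, and they differ by $a_i\pi$. By Lemma \ref{lem:angle} the path is a geodesic, and its winding numbers around these axes are the $a_i$.

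Thus $u\neq1$, and by Theorem \ref{thm:wind}\eqref{w1} the point $uo$ lies in none of the sets $\PP_{q-1}(\,\cdot\,,o)$. Theorem \ref{thm:pp} gives $u\notin N$. Since $q$ is odd, these words represent all nontrivial elements of $(\mathbb Z/q)*(\mathbb Z/q)$. So the homomorphism from this group to $G_q$ defined by $T_H$ and $T_{H'}$ is injective.

\eqref{m2} In a finite quotient of $G_q$, the order of a meridian divides $q$. It also divides $2e$, by Proposition \ref{prop:finite}. Hence all meridians die. They normally generate $G_q$, because $X$ is simply connected.

\eqref{m3} This is Proposition \ref{prop:model}.
\end{proof}

\subsection{Guide to Readers}

Section \ref{sec:lattice} constructs $(X,D)$ and bounds the orders of meridians in finite quotients. Section \ref{sec:model} realizes $G_q$ by a projective variety. Section \ref{sec:lifts} studies the twists on $Z$ and proves Theorem \ref{thm:wind}. Section \ref{sec:pp} proves Theorem \ref{thm:pp}.

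What we take from \cite{Seo} is the notation $\PP_n$ and the three-part layout of the statement of Theorem \ref{thm:wind}. The continuation argument of Section \ref{sec:pp} is patterned on the proof of the Cartan--Hadamard theorem. Theorem \ref{thm:pp} could also be extracted from Gromov's theorem that nonpositively curved orbifolds are developable; see \cite[Chapter III.$\mathcal G$]{BH}. We have not made $e$ explicit.

\section{Reflections and Finite Quotients}\label{sec:lattice}

The Galois conjugate of $f$ is positive definite, so $\Gamma$ acts properly and cocompactly on $\cD$. The action is holomorphic. Let $\Gamma(3)$ be the index two subgroup of elements congruent to $1$. It is torsion-free by Minkowski's lemma, and it is a lattice in $\SO^0(8,2)$.

\begin{lemma}\label{lem:refl}
If $s\in\Gamma\setminus\{1\}$ fixes a point of $\cD$, then $s$ is the reflection in a vector $v\in k^{10}$ such that $f(v)$ is a nonzero square in $k$. Its fixed set consists of the planes in $v^\perp$. Distinct mirrors are disjoint.
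\end{lemma}

\begin{proof}
Point stabilizers are finite, so they inject into $\Gamma/\Gamma(3)\cong\mathbb Z/2$. Hence $s$ is an involution congruent to $r$, and no point lies on two mirrors. After localization at the prime $3\cO$, the lattice $\cO^{10}$ is the sum of the two eigenlattices of $s$. So the $(-1)$-eigenspace is a line, as it is for $r$. Since $\cO$ is principal, this line is spanned by a primitive vector $v\in\cO^{10}$. Modulo $3$, the vector $v$ is a nonzero multiple of the first basis vector. Thus $f(v)$ is a nonzero square in $\cO/3\cO=\mathbb F_9$.

A reflection in a negative vector reverses the orientation of a negative plane, and so exchanges the two components of the space of planes. Hence $f(v)>0$. The description of the fixed set follows, and $f(v)$ is totally positive.

Write $(\,,\,)$ for the bilinear form with $(x,x)=f(x)$. Integrality of $s$ means that $f(v)$ divides $2(x,v)$ for all $x\in\cO^{10}$. The ideal formed by the numbers $(x,v)$ contains $\sqrt2$, so $f(v)$ divides $2\sqrt2$. Therefore $f(v)=\pm(1+\sqrt2)^a(\sqrt2)^b$ for some integers $a,b$. A totally positive number of this form is a square or is $2+\sqrt2$ times a square. The norm of $2+\sqrt2$ is $2$, which is not a square in $\mathbb F_3$. So $2+\sqrt2$ is not a square in $\mathbb F_9$, and the second case does not occur.
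\end{proof}

Each mirror is thus a totally geodesic complex hypersurface. By cocompactness, we can fix $\varepsilon>0$ such that the closed $\varepsilon$-neighborhoods of the mirrors are pairwise disjoint.

\begin{proposition}\label{prop:X}
The group $\Gamma_0$ has finite index in $\Gamma$. The quotient $X$ is a simply connected smooth projective variety, and $D$ is a smooth divisor.
\end{proposition}

\begin{proof}
By Borel density, some $g\in\Gamma(3)$ does not commute with $r$. Then $rgrg^{-1}$ is a nontrivial element of $\Gamma_0\cap\Gamma(3)$, so this normal subgroup of $\Gamma(3)$ is infinite. By the normal subgroup theorem of Margulis \cite[Chapter IV]{Ma}, an infinite normal subgroup of a lattice in $\SO^0(8,2)$ has finite index.

The compact manifold $\cD/(\Gamma_0\cap\Gamma(3))$ has ample canonical bundle, so it is projective. Its quotient $X$ by an involution is projective as well. By Lemma \ref{lem:refl}, near a point of a mirror the map $\cD\to X$ has the form $(z_1,z_2,\dots,z_8)\mapsto(z_1^2,z_2,\dots,z_8)$. Elsewhere it is a local isomorphism. Hence $X$ and $D$ are smooth. By Armstrong \cite{Ar}, $\pi_1(X)$ is the quotient of $\Gamma_0$ by the subgroup generated by the elements with a fixed point. This quotient is trivial.
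\end{proof}

Let $f_0$ be the restriction of $f$ to the hyperplane $x_1=0$. It has signature $(7,2)$. We use the following theorem in the same way as Toledo \cite{To}.

\begin{theorem}[Raghunathan \cite{Ra}]\label{thm:ragh}
Let $\Lambda$ be an arithmetic subgroup of $\Spin(f_0)(k)$, viewed as a cocompact lattice in $\Spin(7,2)$. Then the preimage $\tilde\Lambda$ of $\Lambda$ in the universal covering group of $\Spin(7,2)$ is not residually finite.
\end{theorem}

\begin{proposition}\label{prop:finite}
There is a positive integer $e$ such that every homomorphism from $\pi_1(X\setminus D)$ to a finite group kills $\gamma_i^{2e}$ for all $i$.
\end{proposition}

\begin{proof}
Choose a mirror $L$ above $D_i$, and let $v$ be the corresponding vector. By Lemma \ref{lem:refl} and Witt's cancellation theorem, the form on $v^\perp$ is isometric to $f_0$ over $k$. So $\Spin(f_0)$ acts on the ambient space, fixing $v$. Since $\Gamma_0$ has finite index, we can choose a torsion-free arithmetic subgroup $\Lambda$ of $\Spin(f_0)(k)$ whose image lies in $\Gamma_0$.

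Let $E$ be the unit normal bundle of $L$. The normal space at a plane $P\in L$ is $\operatorname{Hom}(P,\mathbb Rv)$, and the rotations of $P$ act transitively on its unit circle. Therefore
$$E=\SO^0(7,2)/\SO(7)=\Spin(7,2)/\Spin(7).$$
The group $\Spin(7)$ is connected and simply connected, and $L$ is contractible. So $\pi_1(\Spin(7,2))=\pi_1(E)$ is infinite cyclic, generated by the class $z$ of a fiber of $E\to L$. It follows that $\pi_1(\Lambda\backslash E)=\tilde\Lambda$ and $\tilde\Lambda/\langle z\rangle=\Lambda$.

Since $\Lambda$ is residually finite, the intersection of the finite index subgroups of $\tilde\Lambda$ lies in $\langle z\rangle$. By Theorem \ref{thm:ragh} it contains $z^{e_i}$ for some $e_i\geq1$.

Identify $E$ with the boundary of the $\varepsilon$-neighborhood of $L$. This gives a map $\Lambda\backslash E\to X\setminus D$. The induced homomorphism sends $z$ to a conjugate of $\gamma_i^{\pm2}$, because $\cD\to X$ is ramified to order two along $L$. Hence $\gamma_i^{2e_i}$ dies in every finite quotient. Take $e=e_1\cdots e_l$.
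\end{proof}

\section{Projective Models}\label{sec:model}

The next proposition is not special to our pair, and we do not claim it as new. Its proof is the device of cutting a projective bundle away from its orbifold points, used by Kresch--Vistoli \cite{KV}.

\begin{proposition}\label{prop:model}
Let $D$ be a smooth divisor in a smooth projective variety $X$ of dimension $n\geq1$. For all $q,m\geq2$, there is a smooth projective variety of dimension $m$ with fundamental group $G_q(X,D)$.
\end{proposition}

\begin{proof}
Write points of $\mathbb P=\mathbb P^{2m-1}$ as $[a:b]$ with $a,b\in\mathbb C^m$. We first extend $(X\setminus D)\times\mathbb P$ over $D$.

Let $V\subset X$ be a small open set in which $D$ has a reduced equation $s=0$. Let $\tilde V=\{(x,t)\in V\times\mathbb C\mid t^q=s(x)\}$, which is smooth. The group $\mu_q$ of $q$-th roots of unity acts on $\tilde V\times\mathbb P$ by
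$$\zeta\cdot(x,t,[a:b])=(x,\zeta t,[\zeta a:b]).$$
Let $W_V$ be the quotient. The map $(x,t,[a:b])\mapsto(x,[a/t:b])$ identifies the part of $W_V$ over $V\setminus D$ with $(V\setminus D)\times\mathbb P$. Another equation of $D$ is locally $u^qs$ for a unit $u$, and the substitution $(t,a)\mapsto(ut,ua)$ respects this identification. So the spaces $W_V$ and $(X\setminus D)\times\mathbb P$ glue to a compact normal complex space $W\to X$ of dimension $n+2m-1$.

The invariant functions $(b_1/b_j)^q$ and $(b_1/a_j)^q$ are local equations of a Cartier divisor on $W$. On each fiber over $X$, its line bundle pulls back to $\cO_{\mathbb P}(q)$ under a finite surjection from $\mathbb P$. So it is relatively ample, and $W$ is projective.

The action of $\mu_q$ is free except where $t=0$ and one of $a,b$ vanishes. Let $\Sigma\subset W$ be the image of this locus, so that $\dim\Sigma\leq n+m-2$. The variety $U=W\setminus\Sigma$ is smooth. It is the union of $(X\setminus D)\times\mathbb P$ and a smooth divisor with local equation $t=0$, which has one component over each $D_i$. Since $s=t^q$, a meridian of that component projects to a conjugate of $\gamma_i^q$. As $\mathbb P$ is simply connected, van Kampen's theorem gives $\pi_1(U)=G_q(X,D)$.

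Embed $W$ in a projective space and cut it by $n+m-1$ general hyperplanes. The section has dimension $m$ and misses $\Sigma$. It is therefore a projective variety contained in $U$, and it is smooth by Bertini's theorem. A general hyperplane section of a smooth quasi-projective variety of dimension at least three is connected and has the same fundamental group \cite[Part II, Section 5.1]{GM}. Applying this $n+m-1$ times shows that our section has fundamental group $\pi_1(U)$.
\end{proof}

\section{Lifts of Twists}\label{sec:lifts}

We return to the notation of Section \ref{sec:setup}. We need the following theorem of Gromov \cite[Section 4.4]{Gr}; see Allcock \cite{Al} for a detailed treatment. \emph{Let $M$ be a complete simply connected Riemannian manifold of nonpositive curvature, and let $L$ be a complete connected totally geodesic submanifold of codimension two. Then a cyclic cover of $M$ branched along $L$, with the induced length metric, is $\operatorname{CAT}(0)$.}

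\begin{lemma}\label{lem:Z}
Each component of the preimage in $Z$ of the $\varepsilon$-neighborhood of a mirror is the $q$-fold cyclic cover of that neighborhood, branched along the mirror. The space $Z$ is proper and $\operatorname{CAT}(0)$, and the axes are convex.
\end{lemma}

\begin{proof}
The group $K=\pi_1(\cD\setminus\cH)$ is normal in $\pi_1(X\setminus D)$, with quotient $\Gamma_0$. The conjugates of the $\gamma_i^2$ are the meridians of the mirrors. Hence $K_q=\pi_1(Z^\circ)$ is the subgroup of $K$ generated by the $q$-th powers of these meridians.

For a mirror $L$, the space $\cD\setminus L$ is homotopy equivalent to a circle. The resulting homomorphism $K\to\mathbb Z\to\mathbb Z/q$ kills $K_q$ and sends a meridian of $L$ to a generator. So this meridian has order exactly $q$ in $K/K_q$. The punctured $\varepsilon$-neighborhood of $L$ has cyclic fundamental group generated by the meridian, and the first assertion follows.

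In particular, $Z$ is a complete locally compact length space, so it is proper. It is simply connected, because $K_q$ is generated by loops around the axes. It is locally $\operatorname{CAT}(0)$ by Gromov's theorem, and so it is $\operatorname{CAT}(0)$ by the Cartan--Hadamard theorem \cite[II.4.1]{BH}. The projection $Z\to\cD$ does not increase distances, and it maps an axis bijectively onto a mirror, preserving lengths of paths. Hence the axes are convex.
\end{proof}

Distinct axes are at distance at least $2\varepsilon$. The group $G_{2q}$ acts by isometries on $Z$ with quotient $X$, and it acts freely on $Z^\circ$. A meridian of $D$ lifts to half of a small circle around a mirror. This gives the description of $T_H$ in Section \ref{sec:setup}.

Let $h$ be a point of an axis $H$. A short geodesic of $\cD$ issuing from the image of $h$ lifts to geodesics of $Z$ issuing from $h$. These lifts reach all points near $h$, so every geodesic issuing from $h$ starts in this way. Its direction is either tangent to $H$ or \emph{transverse}. A transverse direction is described by a pair $(u,\varphi)$. Here $u\in T_hH$ is the tangential part, with $|u|<1$, and $\varphi$ lies in the $q$-fold cover of the unit normal circle.

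\begin{lemma}\label{lem:angle}
Two geodesics issuing from $h$ in transverse directions $(u,\varphi)$ and $(u',\varphi')$ together form a geodesic if and only if $u'=-u$ and the distance between $\varphi$ and $\varphi'$ is at least $\pi$. A geodesic not contained in $H$ meets $H$ at most once, and does so transversely.
\end{lemma}

\begin{proof}
Let $C$ be the Euclidean cone of angle $2q\pi$. The exponential map of $\cD$ lifts to a homeomorphism from a neighborhood of the origin in $T_hH\times C$ to a neighborhood of $h$. It sends rays to geodesics, and its bi-Lipschitz constant tends to $1$ as the neighborhood shrinks. So angles at $h$ can be computed in $T_hH\times C$. If $\delta$ is the distance between $\varphi$ and $\varphi'$, the cosine of the angle is
$$\langle u,u'\rangle+\sqrt{1-|u|^2}\,\sqrt{1-|u'|^2}\,\cos\min\{\delta,\pi\}.$$
This equals $-1$ exactly when $u'=-u$ and $\delta\geq\pi$. In a $\operatorname{CAT}(0)$ space, two geodesics form a geodesic exactly when they meet at angle $\pi$.

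The angle between a tangent direction and a transverse one is less than $\pi$. So a geodesic cannot run along $H$ and then leave it. Since $H$ is convex, the last assertion follows.
\end{proof}

We can now justify Definition \ref{def:pp}. Let $x,y\notin H$. By properness, the function $h\mapsto d(y,h)+d(h,x)$ has a minimum on $H$. At a minimum $h$, the directions toward $y$ and $x$ are transverse, and their tangential parts are opposite by the first variation formula. The function does not change if $x$ is replaced by $T_H^ax$, while the normal direction toward $x$ turns by $a\pi$. For a suitable $a$, Lemma \ref{lem:angle} shows that $[y,h]\cup[h,T_H^ax]$ is a geodesic. Every minimum then lies on this geodesic, which meets $H$ only once. Hence $h$ is unique.

\begin{proof}[Proof of Theorem \ref{thm:wind}]
\eqref{w1} Invariance is clear, since $G_{2q}$ preserves the orientations of the normal circles. The geodesic $[y,x]$ meets $H$ exactly when $[y,h]\cup[h,x]$ is a geodesic. By Lemma \ref{lem:angle}, this means that $|w_H(y,x)|\geq1$.

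Suppose that $(y_j,x_j)\to(y,x)$, and let $h_j$ be the points of contact. They stay bounded, and every accumulation point is a minimum for $(y,x)$. So $h_j\to h$, and $[h_j,x_j]$ converges uniformly to $[h,x]$. For a small fixed $\rho>0$, a transverse direction at a point of $H$ depends continuously on that point and on the point reached at time $\rho$. Hence the directions toward $x_j$ converge to the direction toward $x$. The same holds for $y$, which proves continuity.

\eqref{w2} This was observed above.

\eqref{w3} Cut $[y,x]$ at the axes $H_i$, and apply $g_i$ to the piece following $H_i$. Since $g_i$ and $g_{i-1}$ agree on $H_i$, the pieces form a path from $y$ to $g_nx$ of length $d(y,x)$. After $y$, it meets only the axes $g_{i-1}H_i$. At such an axis the tangential parts are still opposite, and the normal directions differ by $(w_{H_i}(y,x)+a_i)\pi$. By Lemma \ref{lem:angle} the path is a local geodesic, and hence a geodesic. It is therefore the shortest path touching each of these axes, which gives the winding numbers.
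\end{proof}

\begin{remark}[Further reading]
By Mess \cite{Me}, the Torelli space of genus two is the complement of disjoint totally geodesic divisors in the Siegel space, and their meridians are the separating Dehn twists. This is a model for our twists. Theorem \ref{thm:pp} is analogous to the Greendlinger lemma for the rotating families of Dahmani--Guirardel--Osin \cite{DGO}, and to the work of Dahmani \cite{Da} on large powers of Dehn twists. Those results use hyperbolicity and large constants. Here $Z$ contains flats, and nothing is assumed about the size of $\varepsilon$.
\end{remark}

\section{The Proof of Theorem \ref{thm:pp}}\label{sec:pp}

Fix $o\in Z^\circ$. The points of the orbit $No$ are uniformly separated, so a bounded set contains only finitely many of them. We will use the identity
\begin{equation}\label{eq:flip}
|w_H(y,t_Hx)|=q-|w_H(y,x)|,
\end{equation}
which follows from Theorem \ref{thm:wind}\eqref{w2}.

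\begin{definition}
Let $y\in Z$. A point $x\in No$ is \emph{reduced at $y$} if $x\notin\PP_{q-1}(H,y)$ for every axis $H$ not containing $y$. In this case, an axis $H$ is a \emph{pivot} of $(y,x)$ if $y\in H$ or $|w_H(y,x)|>1$.

The pivots meet $[y,x]$, and we order them from $y$. For a set $I=\{H_1<\dots<H_n\}$ of pivots, we put $x_I=t_{H_1}\cdots t_{H_n}x$. The \emph{class} $[x]_y$ is the set of all the points $x_I$.
\end{definition}

The condition $1<|w|<q-1$ is preserved by $w\mapsto w+q$. So Theorem \ref{thm:wind}\eqref{w3} applies to the passage from $x$ to $x_I$; a pivot through $y$ contributes only an isometry fixing $y$. It shows that $x_I$ is reduced at $y$ and that $d(y,x_I)=d(y,x)$. It also matches the pivots of $(y,x_I)$ with those of $(y,x)$, in order. The absolute winding numbers are unchanged outside $I$, and are changed as in \eqref{eq:flip} on $I$.

Repeating the operation along the pivots matched with a set $J$ gives $x_{I\triangle J}$, where $\triangle$ is the symmetric difference. Indeed, if $s_i,s_i'\in\langle t_{H_i}\rangle$ and $g_i=s_1\cdots s_i$, then
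$$\Big(\prod_{i=1}^n g_{i-1}s_i'g_{i-1}^{-1}\Big)g_n=\prod_{i=1}^n s_i's_i .$$
Hence the classes at $y$ partition the points reduced at $y$. The \emph{length} of a class is the common distance from $y$ to its members. Every class has a member all of whose winding numbers satisfy $|w|\leq q/2$: take for $I$ the set of pivots with $|w|>q/2$.

\begin{definition}
A \emph{section} over $A\subset Z$ assigns to each $y\in A$ a class $\sigma(y)$ at $y$. It is \emph{continuous} if the following holds for every $y\in A$ and $x\in\sigma(y)$. For all $y'\in A$ close to $y$, the class $\sigma(y')$ contains $x$, or else $y$ lies on an axis $H$ and $\sigma(y')$ contains $t_Hx$.
\end{definition}

\begin{remark}\label{rem:open}
We record three facts.
\begin{enumerate}
\item\label{r1} If $x$ and $t_Hx$ are both reduced at $y$, then they lie in the same class. Indeed, either $y\in H$, or $|w_H(y,x)|>1$ by \eqref{eq:flip}; so $H$ is a pivot. It follows that two continuous sections that agree at a point agree near that point.
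\item\label{r2} Fix $x$ and let $y'$ tend to $y$. Then $[y',x]$ tends uniformly to $[y,x]$, so eventually it meets only axes that $[y,x]$ meets. The winding numbers around those not containing $y$ converge.
\item\label{r3} Suppose that $x$ is reduced at $y$, and also at a point $y'$ close enough to $y$. By \eqref{r2}, the pivots of $(y,x)$ not containing $y$ are pivots of $(y',x)$, in the same order. So each member of $[x]_y$ belongs to $[x]_{y'}$, possibly after applying $t_H$ when $y$ lies on an axis $H$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:sheets}
Let $y_0\in Z$ and $R>0$. There are an open ball $B$ centered at $y_0$ and a family of continuous sections over $B$, called \emph{sheets}, with the following properties. Two sheets that agree at one point are equal. Every class of length at most $R$ at a point of $B$ is a value of a sheet.
\end{lemma}

\begin{proof}
We treat the case where $y_0$ lies on an axis $H_0$, and write $t_0=t_{H_0}$. In the other case, omit $H_0$ and put $t_0=1$ throughout.

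Let $F$ be the finite set of $x\in No$ with $d(y_0,x)\leq R+1$, and let $\eta=1/10$. By Remark \ref{rem:open}\eqref{r2}, we can choose $B$ of radius less than $\min\{1,\varepsilon\}$, meeting no axis other than $H_0$, with the following property. For $y\in B$, $x\in F$ and $H\neq H_0$, either
$$|w_H(y,x)-w_H(y_0,x)|<\eta,$$
or neither $[y,x]$ nor $[y_0,x]$ meets $H$. If $[y,x]$ meets $H_0$, then it does so before meeting any other axis, because the distance to $H_0$ is convex along it.

Call $x\in F$ \emph{firm} if $|w_H(y_0,x)|<q/2+\eta$ for all $H\neq H_0$. The ball $B$ and the set of firm points are invariant under $t_0$. For a firm $x$, we have
\begin{equation}\label{eq:firm}
|w_H(y,x)|<q/2+2\eta<q-1\qquad(y\in B,\ H\neq H_0).
\end{equation}
By \eqref{eq:flip}, at least one of $x$ and $t_0x$ is therefore reduced at each $y\in B$. Let $\sigma_x(y)$ be its class. This is well defined by Remark \ref{rem:open}\eqref{r1}, and $\sigma_x=\sigma_{t_0x}$.

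These sections are our sheets. They are continuous by Remark \ref{rem:open}\eqref{r3}: at $y\in H_0$ both $x$ and $t_0x$ are reduced, and at $y\notin H_0$ a reduced point stays reduced nearby. A class of length at most $R$ at $y\in B$ has a member $x$ with all $|w_H(y,x)|\leq q/2$. This member is firm, so the class is $\sigma_x(y)$.

Now suppose that $\sigma_x(y)=\sigma_{x'}(y)$ for firm points $x,x'$ and some $y\in B$. We may replace either point by its image under $t_0$. Since $H_0$ comes first whenever it is a pivot, we may thus assume that $x$ is reduced at $y$ and that $x'=x_J$, where $J$ is a set of pivots not containing $H_0$.

For $H\in J$, the point $x'$ has absolute winding number $q-|w_H(y,x)|$ around the matching axis. Applying \eqref{eq:firm} to both $x$ and $x'$ shows that $|w_H(y,x)|$ is within $2\eta$ of $q/2$. So for every $y'\in B$, the number $|w_H(y',x)|$ is within $4\eta$ of $q/2$. As $q\geq3$, it lies strictly between $1$ and $q-1$. Thus $[y',x]$ meets all the axes of $J$. It meets them in an order independent of $y'$, because $B$ is connected and the crossing points move continuously on disjoint axes.

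If $x$ is reduced at $y'$, it follows that $x'\in[x]_{y'}$. Otherwise $t_0x$ is reduced at $y'$, so $x$ is reduced at $t_0y'\in B$. Then $x'\in[x]_{t_0y'}$, and hence $t_0x'\in[t_0x]_{y'}$. In both cases $\sigma_x(y')=\sigma_{x'}(y')$.
\end{proof}

\begin{proposition}\label{prop:section}
There is a continuous section $\sigma$ over $Z$ with $\sigma(o)=\{o\}$. It satisfies $\sigma(gy)=g\,\sigma(y)$ for all $g\in N$ and $y\in Z$.
\end{proposition}

\begin{proof}
By Remark \ref{rem:open}\eqref{r1}, a continuous section agrees with a sheet near each point. So the set where two continuous sections agree is both open and closed. A continuous section over a connected set is therefore determined by any one of its values.

The point $o$ is reduced at $o$ and has no pivots, so $\{o\}$ is a class at $o$. Along a continuous section, the lengths at $y$ and at a nearby point $y'$ differ by at most $d(y,y')$. Hence any continuation of $\{o\}$ along an initial part of $[o,y]$ has length at most $d(o,y)$. Cover $[o,y]$ by a finite chain of balls from Lemma \ref{lem:sheets}, with $R=d(o,y)+1$. Using their sheets in turn, we continue $\{o\}$ along all of $[o,y]$. Let $\sigma(y)$ be the final value.

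Consecutive sheets agree on the intersection of their balls, since this intersection is convex. For $y'$ close to $y$, the geodesic $[o,y']$ runs through the same chain of balls. So $\sigma(y')$ is given by the same final sheet, and $\sigma$ is continuous.

For an axis $H$, the assignment $y\mapsto t_H\,\sigma(t_Hy)$ is another continuous section over $Z$. It agrees with $\sigma$ at any $y\in H$, because $H$ is a pivot there. Hence it equals $\sigma$. The elements $t_H$ generate $N$, so the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pp}]
Let $g\in N$, and suppose that $x=go$ lies in none of the sets $\PP_{q-1}(H,o)$. Then $x$ is reduced at $o$. For $y\in[o,x]$, the geodesic $[y,x]$ is a part of $[o,x]$, and it has the same winding numbers around the axes that it meets after $y$. So $x$ is reduced at $y$ as well.

By Remark \ref{rem:open}\eqref{r3}, the assignment $y\mapsto[x]_y$ is a continuous section over $[o,x]$. Its value at $y=x$ is $\{x\}$, and by Proposition \ref{prop:section} we also have $\sigma(x)=g\,\sigma(o)=\{x\}$. The two sections therefore agree on all of $[o,x]$. At $y=o$ this gives $x\in\sigma(o)=\{o\}$. Since $N$ acts freely on $Z^\circ$, we conclude that $g=1$.
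\end{proof}

\begin{thebibliography}{ABCKT}

\bibitem[Al]{Al} D.~Allcock, \emph{Asphericity results for certain rational surfaces}, Math. Ann. \textbf{317} (2000).

\bibitem[ABCKT]{ABCKT} J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick and D.~Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem[AF]{AF} J.~Aramayona and L.~Funar, \emph{Quotients of the mapping class group by power subgroups}, arXiv:1804.10440.

\bibitem[Ar]{Ar} M.~A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem[BK]{BK} F.~Bogomolov and L.~Katzarkov, \emph{Complex projective surfaces and infinite groups}, Geom. Funct. Anal. \textbf{8} (1998), 243--272.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

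\bibitem[BKT]{BKT} Y.~Brunebarbe, B.~Klingler and B.~Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. \textbf{162} (2013), 2797--2813.

\bibitem[CK]{CK} F.~Catanese and J.~Koll\'ar, \emph{Trento examples}, in Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem[Da]{Da} F.~Dahmani, \emph{The normal closure of big Dehn twists and plate spinning with rotating families}, Geom. Topol. \textbf{22} (2018), 4113--4144.

\bibitem[DGO]{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[De]{De} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris \textbf{287} (1978), 203--208.

\bibitem[EF]{EF} P.~Eyssidieux and L.~Funar, \emph{Orbifold K\"ahler groups related to mapping class groups}, arXiv:2112.06726.

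\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987, 75--263.

\bibitem[GT]{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.

\bibitem[Ko]{Ko} T.~Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012), 1541--1590.

\bibitem[KV]{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem[Ma]{Ma} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\b
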